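\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Hp}{\mathcal{H}_\bullet}
\newcommand{\Kr}{\widetilde{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\operatorname{id}}

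\begin{document}

\title{Thom isomorphisms and free summands of stably free modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a module over a commutative ring $R$ with $P\oplus R\cong R^n$. We prove that $P$ has a free summand of rank $r-1$ whenever $n$ is divisible by the complex James number $b_r$. More precisely, over every nonzero commutative ring we determine which projections $\GL_n/\GL_{n-r}\to\GL_n/\GL_{n-s}$ admit a section. This answers a question of Raynaud, and the answer does not depend on the ring. The sections come from Thom isomorphisms over projective spaces, which we construct in the unstable motivic homotopy category over $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

A module $P$ over a commutative ring $R$ with $P\oplus R^s\cong R^n$ need not be free, and one may ask how large a free summand it must have. The universal such module lives on the Stiefel variety $V_s(n)=\GL_n/\GL_{n-s}$. It has a free summand of rank $r-s$ exactly when the projection
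\[
V_r(n)\to V_s(n),\qquad 1\le s<r\le n,
\]
has a section. Raynaud \cite{Ra68} raised the question of when this happens.

For complex Stiefel manifolds and continuous sections the answer is classical. For $s\ge2$ there is no section unless $s=n-1$ \cite{Su70}. For $s=1$, Atiyah--Todd \cite{AT60} and Adams--Walker \cite{AW65} proved that a section exists if and only if $n$ is divisible by the James number $b_r$ of Definition~\ref{def:james}. The first values are
\[
b_2=2,\qquad b_3=b_4=24,\qquad b_5=b_6=2880.
\]
On the algebraic side, the strongest results known to us are the following.
\begin{itemize}
\item Elementary formulas give sections over $\Z$ if $s=n-1$, or if $s=1$, $r=2$ and $n$ is even.
\item In characteristic zero the topological conditions are necessary. In positive characteristic, partial necessary conditions were found by Raynaud \cite{Ra68} and, for $s\ge2$, by Gant \cite{Ga25}.
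\item For $s=1$ and $24\mid n$, Gant and Williams \cite{GW25a} obtained sections over $\Q$ when $r=3$, and over $\mathbb{R}$ and quadratically closed fields of characteristic zero when $r=4$. In \cite{GW25b} they settled the case $s=1$ for all $r$ over algebraically closed fields of characteristic zero. Their proofs rest on computations of motivic homotopy groups of spheres.
\end{itemize}
We answer the question over every base.

\begin{theorem}[Theorem~\ref{thm:main}]
Let $A$ be a nonzero commutative ring and $1\le s<r\le n$. The projection $V_r(n)\to V_s(n)$ has a section over $A$ if and only if either $s=n-1$, or $s=1$ and $b_r\mid n$.
\end{theorem}

\noindent The main part is the existence of sections over $\Z$. In terms of modules it reads as follows.

\begin{theorem}[Theorem~\ref{thm:exist}]
Let $R$ be a commutative ring and $P\oplus R\cong R^n$. If $b_r\mid n$, then $P$ has a free summand of rank $r-1$.
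\end{theorem}

\noindent For example, $P\oplus R\cong R^{24}$ always implies $P\cong P'\oplus R^3$. We are not aware of an earlier case with $r\ge3$ over $\Z$ or in a prescribed positive characteristic.

Our approach is related to an idea of Ananyevskiy \cite[\S5]{An21}. A family of linear automorphisms acts on the Thom space of a trivial bundle, and for the family $\SL_2$ this action is essentially the Hopf map $\nu$. Consequently, Thom isomorphisms force motivic homotopy classes to vanish. In \cite{An21} the nonvanishing of $\nu$ rules out Thom isomorphisms in $\A^1$-homology. We use a similar implication in the forward direction. A section exists once the top cell of a certain Thom space over $\PP^{r-1}$ splits off. Classically the first two obstructions to this splitting are multiples of $\eta$ and $\nu$, which accounts for $b_2=2$ and $b_3=24$. We remove all the obstructions, without computing the groups that contain them, by constructing a Thom isomorphism.

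\begin{theorem}[Theorem~\ref{thm:thom}]
Let $J\to\PP^{r-1}_\Z$ be the standard Jouanolou device. Let $E,E'$ be vector bundles over $J$ of the same rank $m\ge 2r+3$, with $[E']-[E]=n([\OO(1)]-1)$ and $b_r\mid n$. Then the fibrewise Thom spaces of $E$ and $E'$ are isomorphic in the unstable pointed motivic homotopy category over $J$.
\end{theorem}

The overall plan is the topological one of James, Atiyah and Adams--Walker, see \cite{Ja76}. The use of power maps of line bundles goes back to Adams \cite{Ad63}. A stable motivic version of his argument is part of the motivic Adams conjecture of Ananyevskiy--Elmanto--R\"ondigs--Yakerson \cite{AERY}, and stable information can be desuspended by the theorem of Asok--Bachmann--Hopkins \cite{ABH}. These two papers work over a field with the exponential characteristic inverted, and we do not use them. Instead we carry out each step over $\Z$ with an explicit number of suspensions, and $b_r$ is large enough to accommodate all of them.

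Section~\ref{sec:prelim} collects the basic constructions, and Section~\ref{sec:james} contains the arithmetic of the numbers $b_r$. We construct the Thom isomorphisms in Section~\ref{sec:thom} and turn them into sections in Section~\ref{sec:exist}. Section~\ref{sec:nonexist} shows that there are no other sections in any characteristic.

The following notation is used in all sections.

\medskip
\begin{tabular}{l|l}
$\Hp(B)$ & the pointed unstable motivic homotopy category over $B$ \cite{MV99}\\
$S^E$ & $E/(E-0)\in\Hp(B)$, for a vector bundle $E$ over $B$\\
$\Th(E)$ & the same quotient in $\Hp(\Z)$, for $B$ smooth over $\Z$\\
$\T^N$ & $\A^N/(\A^N-0)$, the $N$-th smash power of $\T\cong S^1\wedge\Gm$\\
$\Sigma$ & the simplicial suspension\\
$v_p$ & the $p$-adic valuation
\end{tabular}

\section{Preliminaries on Stiefel varieties and Thom spaces}\label{sec:prelim}

\begin{definition}
The \textit{Stiefel variety} $V_r(n)$ is the smooth affine $\Z$-scheme whose $R$-points are the pairs $\Phi\colon R^r\to R^n$, $\Psi\colon R^n\to R^r$ with $\Psi\Phi=\id$. It carries the vector bundle $P_r=\ker\Psi$. The projection to $V_s(n)$ keeps the first $s$ columns of $\Phi$ and the first $s$ rows of $\Psi$.

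Let $V^\circ_r(n)\subset\A^{nr}$ be the open subscheme of matrices $\Phi$ of rank $r$. Forgetting $\Psi$ gives an affine bundle $V_r(n)\to V_r^\circ(n)$, and hence an $\A^1$-equivalence.
\end{definition}

\begin{lemma}[{\cite{Ra68}}]\label{lem:universal}
For a commutative ring $A$ the following are equivalent:
\begin{enumerate}
\item $V_r(n)\to V_s(n)$ has a section over $A$,
\item $P_s$ has a free summand of rank $r-s$ over $V_s(n)_A$,
\item for every commutative $A$-algebra $R$, every module $P$ with $P\oplus R^s\cong R^n$ has a free summand of rank $r-s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The modules in (3) are the pullbacks of $P_s$ along $R$-points. A lift of such a point to $V_r(n)$ is the same as a pair of maps $R^{r-s}\to P\to R^{r-s}$ whose composition is the identity.
\end{proof}

\begin{example}\label{ex:easy}
A stably free module of rank one is free, as one sees by taking determinants. This gives a section for $s=n-1$.

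For even $n$, let $\Omega$ be the standard alternating matrix. If $w^tv=1$, then $\Phi=(v,\Omega w)$ and $\Psi=(w,\Omega v)^t$ satisfy $\Psi\Phi=\id$. This gives a section of $V_2(n)\to V_1(n)$.
\end{example}

We use the following standard facts from \cite{MV99}. For smooth $f$ the functor $f^*$ has a left adjoint $f_\#$ satisfying the projection formula. Being an isomorphism in $\Hp(B)$ is Zariski local on $B$. For a closed embedding $Z\subset Y$ of smooth $\Z$-schemes there is a purity isomorphism $Y/(Y-Z)\cong\Th(N_{Z/Y})$, natural for morphisms $Y'\to Y$ transversal to $Z$. We also use the Quillen--Suslin theorem that vector bundles over $\A^N_\Z$ are trivial.

\begin{definition}\label{def:collapse}
Let $U$ be open in a smooth scheme $Y$, and let $G\colon U\to\A^N$ be a morphism whose zero locus $Z$ is closed in $Y$. We put
\[
\langle G\rangle\colon Y\to Y/(Y-Z)=U/(U-Z)\xrightarrow{G}\T^N .
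\]
This map sends $Y-Z$ to the base point, and it does not change when $U$ is shrunk around $Z$. Applied to $Y\times\A^1$, the construction gives $\A^1$-homotopies.
\end{definition}

\begin{lemma}\label{lem:kappa}
Let $E$ be a vector bundle over $B$. Collapsing the subsheaf $((E-0)\times\A^1)\cup(E\times\{1\})$ gives an $\A^1$-equivalence over $B$
\[
\kappa\colon (E\oplus\OO)-0\to S^E\wedge\Gm .
\]
\end{lemma}
\begin{proof}
The subsheaf is the pushout of $(E-0)\times\A^1\leftarrow E-0\to E$. The left map is a monomorphism and an $\A^1$-equivalence, so the subsheaf is contractible over $B$. By Zariski excision the quotient by $(E-0)\times\A^1$ is $S^E\wedge(\Gm)_+$. Collapsing the image of $E\times\{1\}$ gives $S^E\wedge\Gm$.
\end{proof}

\begin{definition}\label{def:lambda}
Let $N\ge3$. The group $\SL_N(\Z)$ is generated by elementary matrices, so it acts trivially on $\T^N$ in $\Hp(\Z)$. In particular, even permutations of the factors act trivially. Hence the result of applying an endomorphism of $\T$ to one factor of $\T^N$ does not depend on the factor. We denote by $u$ and $\delta_k$ the endomorphisms obtained in this way from $z\mapsto-z$ and $z\mapsto z^k$, $k\ge1$. Every element of $\GL_N(\Z)$ acts as $\id$ or $u$.

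Put $\Lambda=\Z[u]/(u^2-1)$ and
\[
[k]=1+u+\dots+u^{k-1}\in\Lambda .
\]
Since $\T^N$ is a double suspension, $[\T^N,\T^N]$ is an abelian group, and we have an additive map $\Lambda\to[\T^N,\T^N]$. It takes products to compositions: postcomposition is always additive, and precomposition with $u$ is additive because $u$ is a suspension.
\end{definition}

The stable form of the next lemma is well known, see \cite{DI13}.

\begin{lemma}\label{lem:power}
For $N\ge3$ one has $\delta_k=[k]$ as endomorphisms of $\T^N$ in $\Hp(\Z)$.
\end{lemma}
\begin{proof}
Apply Definition~\ref{def:collapse} to $\PP^1$ pointed at $\infty$, and identify $\PP^1$ with $\T$ by $\langle z\rangle$. Let $k\ge 2$. The family $z^{k-1}(z-t)$ shows that $\delta_k=\langle z^{k-1}(z-1)\rangle$. The zeros $0$ and $1$ are disjoint over $\Z$, so this map factors as $\PP^1\xrightarrow{h}\T\vee\T\to\T$, the second map being the fold map.

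The component of $h$ at $0$ is $u\delta_{k-1}$, by the family $z^{k-1}(tz-1)$ on $\{tz\neq1\}$. The component at $1$ is $\langle z-1\rangle=\langle z\rangle$, by the family $(1+t(z-1))^{k-1}(z-1)$ on $\{1+t(z-1)\ne0\}$.

The identity of $\Sigma(\T\vee\T)$ is the sum of the two idempotents given by the summands, as one checks on each summand. Precomposition with $\Sigma h$ is additive. Therefore $\Sigma\delta_k=\Sigma(u\delta_{k-1})+\id$, and the claim follows by induction on $k$.
\end{proof}

\begin{definition}\label{def:J}
Fix $r\ge2$ and put $d=r-1$. Let $J=J_r$ be the $\Z$-scheme of idempotent $r\times r$ matrices $\pi$ of rank one. Equivalently, $\pi$ has trace $1$ and all its $2\times2$ minors vanish. The scheme $J$ is smooth and affine of Krull dimension $2d+1$, and $\pi\mapsto\im\pi$ is an affine bundle $J\to\PP^d$. Let $L=(\im\pi)^\vee$ be the pullback of $\OO(1)$. Then
\[
K_0(J)=\Z[x]/(x^r),\qquad x=[L]-1 .
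\]
Let $U_1,\dots,U_r\cong\A^{2d}$ be the preimages of the standard charts of $\PP^d$. Let $F\subset U_1$ be the fibre over the line spanned by the first basis vector $e_1$. We use the coordinates $a',\phi'\in\A^d$ on $U_1$ given by
\[
\pi=a\phi,\qquad a=(1,a')^t,\qquad \phi=(1-\phi'\cdot a',\ \phi').
\]
In these coordinates $F=\{a'=0\}$.
\end{definition}

\section{James numbers and Adams operations}\label{sec:james}

\begin{definition}\label{def:james}
The \textit{James number} $b_r$ is defined by
\[
v_p(b_r)=\max\left\{j+v_p(j)\ \middle|\ 1\le j\le \tfrac{r-1}{p-1}\right\}
\]
for primes $p\le r$, and $v_p(b_r)=0$ for $p>r$.
\end{definition}

\begin{definition}
Put $\Kr=x\Z[x]/(x^r)$, with the Adams operations $\psi^k(x)=(1+x)^k-1$. For a prime $p$, let $W_p\subset\Kr$ be the subgroup generated by the elements
\[
[L^{\otimes ak}]-[L^{\otimes a}],\qquad a\in\Z,\quad k\ge1,\quad p\nmid k.
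\]
Thus $W_p$ is the sum of the images of $\psi^k-1$ for these $k$.
\end{definition}

In the rest of the section we fix $p$ and write $v=v_p$. Put $y=\log(1+x)$ and $\epsilon_i=y^i/i!$, so that $\psi^k\epsilon_i=k^i\epsilon_i$ and $x=\sum_{i\ge1}\epsilon_i$. The Artin--Hasse exponential is $p$-integral, so there is a coordinate $z\in x+x^2\Z_{(p)}[[x]]$ with
\[
y=\sum_{a\ge0}z^{p^a}/p^a .
\]

\begin{lemma}\label{lem:coeff}
The coefficient $c_{i,M}$ of $z^M$ in $\epsilon_i$ vanishes unless $M\ge i$ and $M\equiv i \pmod{p-1}$. It satisfies
\[
v(c_{i,M})\ge v(i)-\min(v(i),v(M))-\left\lfloor\tfrac{M-1}{p-1}\right\rfloor .
\]
\end{lemma}
\begin{proof}
The coefficient is a sum of terms $C/(i!\,p^{\sum at_a})$, where $\sum t_a=i$, $\sum t_ap^a=M$ and $C=i!/\prod t_a!$. This gives the first claim. Each $t_aC/i$ is an integer, hence so is $MC/i$. Since $C$ is an integer too, $v(C)\ge v(i)-\min(v(i),v(M))$. Finally, the integer $v(i!)+\sum at_a$ is at most $\frac{i-1}{p-1}+\frac{M-i}{p-1}$.
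\end{proof}

The next statement is a version for complex $K$-theory of the computation of Adams and Walker \cite{AW65}.

\begin{theorem}\label{thm:arith}
If $b_r\mid n$, then $nx\in W_p$ for every prime $p$.
\end{theorem}
\begin{proof}
For a prime $q\neq p$ the operation $\psi^q$ is nilpotent on $\Kr/q$, so $\Kr/W_p$ is $q$-divisible. Hence $\Kr/W_p$ is a finite $p$-group. It therefore suffices to show that $n\epsilon_i\in W_p\otimes\Z_p$ for $1\le i\le d$.

Since $v(n)\ge\lfloor d/(p-1)\rfloor$, Lemma~\ref{lem:coeff} gives $n\epsilon_i\in\Kr\otimes\Z_p$. If $p-1$ divides $i$, only the exponents $M=j(p-1)\le d$ occur, and
\[
v(nc_{i,M})\ge v(n)+v(i)-v(j)-(j-1)\ge 1+v(i).
\]
Let $k$ be a primitive root modulo $p^2$, with $k=3$ for $p=2$. Leave aside the case of $p=2$ and even $i$. Then $v(k^i-1)$ equals $1+v(i)$ if $p-1$ divides $i$, and $0$ otherwise. So $n\epsilon_i/(k^i-1)$ is $p$-integral, and $\psi^k-1$ takes it to $n\epsilon_i$.

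Now let $p=2$ and let $i$ be even, so that $v(3^i-1)=2+v(i)$. Let $D$ be the even number among $d$ and $d+1$. Put $R_D=x\Z_2[x]/(x^{D+1})$ and $\sigma=\psi^{-1}$. The element $w=x+\sigma x=x^2/(1+x)$ is $\sigma$-invariant, and the elements $xw^j$, $0\le j<D/2$, form a basis of $R_D$ over $\Z_2[\sigma]/(\sigma^2-1)$. Hence on $R_D$ we have
\[
\ker(1-\sigma)=\im(1+\sigma),\qquad \ker(1+\sigma)=\im(1-\sigma).
\]

By the above estimate we can write
\[
\frac{2n\epsilon_i}{3^i-1}=\tau+cz^D\in R_D\otimes\Q,\qquad \tau\in R_D,
\]
where $c=0$ if $D=d$, and $c$ is the coefficient of $z^D$ on the left if $D=d+1$. In the second case put $\mu=\min(v(i),v(D))$. Lemma~\ref{lem:coeff} and $v(n)\ge d$ give $v(c)\ge-1-\mu$, while $v(3^D-3^i)\ge2+\mu$. So in both cases
\[
\omega=\tfrac12(3^i-1)\tau-\tfrac12(3^D-3^i)cz^D
\]
belongs to $R_D$. Its image in $\Kr\otimes\Z_2$ is $n\epsilon_i$.

Since $z^D=y^D$ in $R_D$, both $\tau$ and $\omega$ are $\sigma$-invariant, and $(\psi^3-1)\tau=2\omega$. Write $\tau=(1+\sigma)\tau_1$. Then $\omega-(\psi^3-1)\tau_1$ is killed by $1+\sigma$, whence
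\[
\omega\in(\psi^3-1)R_D+(\sigma-1)R_D .
\]
The operation $\sigma$ is the $2$-adic limit of the operations $\psi^{2^j-1}$, and $W_2\otimes\Z_2$ is closed. Therefore $n\epsilon_i\in W_2\otimes\Z_2$.
\end{proof}

\begin{lemma}[{Atiyah--Todd \cite{AT60}}]\label{lem:AT}
Let $n\ge 1$. If $(x/y)^n$ has integer coefficients modulo $x^r$, then $b_r\mid n$.
\end{lemma}
\begin{proof}
Put $q=z^{p-1}$ and $h=y/z-1=\sum_{a\ge1}q^{(p^a-1)/(p-1)}/p^a$. Then $(1+h)^n$ is $p$-integral modulo $z^r$. Let $1\le j\le d/(p-1)$, and assume inductively that $v(n)\ge t+v(t)$ for $1\le t<j$. Then $v\binom nt=v(n)-v(t)$ for $1\le t\le j$.

The coefficient of $q^j$ in $h^j$ is $p^{-j}$. For $t<j$, the coefficient of $q^j$ in $h^t$ is a sum of terms $C/p^e$ with $e<j$ and $jC/t\in\Z$, as in Lemma~\ref{lem:coeff}. Its valuation thus exceeds $v(t)-v(j)-j$. So the coefficient of $q^j$ in $(1+h)^n$ has valuation exactly $v(n)-v(j)-j$, and this must be nonnegative.
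\end{proof}

\section{Unstable Thom isomorphisms over the integers}\label{sec:thom}

\begin{definition}\label{def:degree}
Since $U_i$ is an affine space, pullback is a bijection
\[
\Hom_{\Hp(\Z)}(\T^m,\T^m)\xrightarrow{\simeq}\Hom_{\Hp(U_i)}(\T^m,\T^m).
\]
Its inverse is restriction to any $\Z$-point of $U_i$.

Let $E,E'$ be vector bundles of rank $m\ge3$ over $J$, trivialized over $U_1$. A morphism $S^E\to S^{E'}$ in $\Hp(J)$ \textit{has degree} $\lambda\in\Lambda$ if its restriction to $U_1$ is the pullback of $\lambda$. Degrees multiply under composition. A change of trivialization acts through its value at the origin, which lies in $\GL_m(\Z)$. So it multiplies the degree by $1$ or $u$.
\end{definition}

\begin{lemma}\label{lem:nilp}
An endomorphism $\theta$ of $\mathcal Y\in\Hp(J)$ that is nilpotent Zariski locally on $J$ is nilpotent.
\end{lemma}
\begin{proof}
By induction it suffices to consider an open set $B=B_1\cup B_2$ with $\theta^a$ null over $B_1$ and $\theta^b$ null over $B_2$. In $\Hp(B)$ there is a cofibre sequence
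\[
\mathcal Y\wedge (B_1)_+\to\mathcal Y\xrightarrow{q}\mathcal Y\wedge(B/B_1).
\]
By adjunction $\theta^a$ is null on the first term, so $\theta^a=hq$ for some $h$. Since $B/B_1=B_2/(B_1\cap B_2)$, the projection formula for $B_2\subset B$ shows that $\theta^b\wedge\id_{B/B_1}$ is null. Hence $\theta^{a+b}=hq\theta^b=h(\theta^b\wedge\id)q$ is null.
\end{proof}

The following lemma replaces Adams's ``Dold theorem mod $k$'' \cite{Ad63}. It uses three suspensions, whatever $r$ and $k$ are.

\begin{lemma}\label{lem:dold}
Let $M$ be a line bundle over $J$ and $k\ge1$. There are morphisms
\[
S^M\wedge\T^3\to S^{M^{\otimes k}}\wedge\T^3,\qquad S^{M^{\otimes k}}\wedge\T^3\to S^M\wedge\T^3
\]
in $\Hp(J)$ whose degrees are powers of $[k]$.
\end{lemma}
\begin{proof}
The $k$-th power map $M\to M^{\otimes k}$ induces $f\colon S^M\to S^{M^{\otimes k}}$. Any local trivialization of $M$ identifies $f$ with $z\mapsto z^k$. By Lemma~\ref{lem:power}, $f\wedge\id$ has degree $[k]$.

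Let $C$ be the mapping cone of $f$ and consider the Puppe sequence
\[
S^M\wedge\T^2\to S^{M^{\otimes k}}\wedge\T^2\xrightarrow{i}C\wedge\T^2\xrightarrow{\partial}\Sigma S^M\wedge\T^2\to\Sigma S^{M^{\otimes k}}\wedge\T^2 .
\]
Let $\theta$ act on every term by $z\mapsto z^k$ on the first factor of $\T^2$. It commutes with all the maps.

Over an open set where $M$ is trivial, the first two terms are $\T^3$. There both $\theta$ and $f\wedge\id$ equal $\delta_k$, by Definition~\ref{def:lambda}. So $\theta i=i\theta$ and $\partial\theta=\theta\partial$ are null over this set. The first relation gives a factorization $\theta=\theta'\partial$ on $C\wedge\T^2$, and the second shows that $\theta^2=\theta'\partial\theta$ is null. By Lemma~\ref{lem:nilp}, some power $\theta^e$ is null on $C\wedge\T^2$ over $J$.

It follows that $\theta^e\partial=\partial\theta^e$ is null. Thus the endomorphism $\theta^e$ of $\Sigma S^M\wedge\T^2$ factors through $\Sigma f\wedge\id$. Smashing with $\Gm$, we obtain
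\[
g\colon S^{M^{\otimes k}}\wedge\T^3\to S^M\wedge\T^3,\qquad g\circ(f\wedge\id)=\theta^e .
\]
Over $U_1$ we have $g\theta=g\circ(f\wedge\id)=\delta_k^e$. So $g\theta$ has degree $[k]^e$.
\end{proof}

\begin{theorem}\label{thm:thom}
Let $E,E'$ be vector bundles over $J$ of the same rank $m\ge2r+3$. Suppose that $[E']-[E]\in W_p$ for every prime $p$. Then $S^E\cong S^{E'}$ in $\Hp(J)$. In particular, this holds if $[E']-[E]=nx$ and $b_r\mid n$.
\end{theorem}
\begin{proof}
The scheme $J$ is affine of dimension $2d+1\le m-4$. By the theorems of Serre and Bass \cite[Theorem~I.2.3]{We13}, every class in $K_0(J)$ of rank at least $2d+1$ is the class of a vector bundle, and bundles of rank $m$ with the same class are isomorphic.

Fix a decomposition $E=\OO^3\oplus E''$ and trivializations of $E''$ and $E'$ over $U_1$. Let $I\subset\Lambda$ be the set of degrees of morphisms $S^E\to S^{E'}$. Using the factor $\T^3$ of $S^E$, we can add and subtract such morphisms and precompose them with $u$. Hence $I$ is an ideal.

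Fix a prime $p$ and write $[E']-[E]=\sum_{i=1}^l([M_i']-[M_i])$. Here, in each pair of line bundles, one is the $k_i$-th power of the other, with $p\nmid k_i$. Put $E_0=E$. Given $E_{i-1}$, choose a bundle $G_i$ of class $[E_{i-1}]-[M_i]-3$. Then
\[
E_{i-1}\cong M_i\oplus\OO^3\oplus G_i,\qquad\text{and we put}\quad E_i=M_i'\oplus\OO^3\oplus G_i .
\]
We have $E_l\cong E'$. Smash the morphisms of Lemma~\ref{lem:dold} with $S^{G_i}$ and compose them. This shows that $I$ contains an element $\lambda_p$ which is a product of elements $[k]$ with $p\nmid k$.

Let $\mathfrak m\subset\Lambda$ be a maximal ideal, of residue characteristic $p$. If $u\equiv1$ modulo $\mathfrak m$, then $[k]\equiv k$ and $\lambda_p\notin\mathfrak m$. If $u\equiv-1$, then $[k]\equiv1$ for odd $k$ and $\lambda_2\notin\mathfrak m$. Therefore $I=\Lambda$, and there is a morphism $g\colon S^E\to S^{E'}$ of degree $1$.

The morphism $g$ is an isomorphism over $U_1$. The charts $U_i$ have a common $\Z$-point, lying over $[1:\dots:1]$, and both bundles are trivial over each chart. By Definition~\ref{def:degree}, $g$ is an isomorphism over every $U_i$, hence over $J$. The last assertion follows from Theorem~\ref{thm:arith}.
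\end{proof}

\begin{remark}
After adding a trivial summand and stabilizing, Theorem~\ref{thm:thom} identifies the Thom spectrum of $\OO(1)^{\oplus n}$ over $\PP^{r-1}$ with that of the trivial bundle whenever $b_r\mid n$. So this bundle has a Thom isomorphism in every triangulated motivic category in the sense of \cite{An21}, over every base.
\end{remark}

\section{Thom isomorphisms and existence of sections}\label{sec:exist}

\begin{definition}
Let $\gamma\colon J\to\Spec\Z$ be the structure morphism. We call $\mathcal Y\in\Hp(J)$ \textit{reducible} if the projection
\[
\gamma_\#\mathcal Y\to\gamma_\#\bigl(\mathcal Y\wedge J/(J-F)\bigr)
\]
has a right inverse in $\Hp(\Z)$. For $\mathcal Y=S^E$ this is the projection of $\Th(E)$ onto its top cell. Reducibility is invariant under isomorphisms in $\Hp(J)$. It is preserved by smashing with $\T$ and with $\Gm$.
\end{definition}

The next construction is a variant of Voevodsky's collapse map for projective space \cite[\S2]{Vo03}.

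\begin{lemma}\label{lem:PT}
There is a vector bundle $E_0$ over $J$ with $[E_0]=r^2-r[L]$ such that $S^{E_0}$ is reducible.
\end{lemma}
\begin{proof}
Put $N=r^2-1$. Let $X$ be the scheme of pairs $(A,B)$ of $r\times r$ matrices with $\tr(AB)=1$, modulo $(A,B)\sim(cA,c^{-1}B)$. The map $X\to\PP^N$, $(A,B)\mapsto[A]$, is an affine bundle. Let $H\subset X$ be the preimage of the hyperplane $\tr A=0$. On $X-H$ we normalize $\tr A=1$. Then $B$ is determined by its class modulo scalar matrices, so $X-H\cong\A^{2N}$.

Let $Z\subset X$ be the closed subscheme on which the $2\times2$ minors of $A$ vanish and $A=\tr(A)\,AB$. The entries of $A$ generate the unit ideal, so $Z$ does not meet $H$. Thus
\[
Z=\{(\pi,B)\mid \pi\in J,\ \pi B=\pi\}.
\]
Via $B-1$, this is the total space of the vector bundle $\Hom(\OO^r,\ker\pi)$ over $J$. Denote its projection by $w\colon Z\to J$, and let $E_0$ be the restriction of $N_{Z/X}$ to the zero section.

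The tangent bundle of $J$ is $\Hom(\im\pi,\ker\pi)\oplus\Hom(\ker\pi,\im\pi)$, and $[\ker\pi]=r-[L^{-1}]$. Hence
\[
[E_0]=2N-(r[L]+r[L^{-1}]-2)-r(r-[L^{-1}])=r^2-r[L].
\]
Each $w^{-1}(U_i)$ is an affine space, so $N_{Z/X}$ is trivial over it. Therefore $S^{E_0}\to w_\#S^{N_{Z/X}}$ is an isomorphism over each $U_i$, and so over $J$.

Put $Z_F=w^{-1}(F)\cong\A^N$. Apply purity to $Z\subset X$ and to $Z-Z_F\subset X-Z_F$. It identifies the projection of $\Th(E_0)$ onto its top cell with the second map in
\[
X/H\to X/(X-Z)\to X/(X-Z_F).
\]
It suffices to show that the composition is an isomorphism.

On $(X-H)\times\A^1$ consider the $N$ functions
\[
G_t=\bigl(A_{ij}\ \ (i\ge2,\ j\ge1),\qquad A_{1j}-t\,(AB)_{1j}\ \ (j\ge2)\bigr).
\]
Their zero locus is closed in $X\times\A^1$. Indeed, it is given by the homogeneous equations $A_{ij}=0$ for $i\ge2$ and $A_{1j}=tA_{11}(AB)_{1j}$ for $j\ge 2$, and these force $\tr A=A_{11}$ to be invertible. So $\langle G_t\rangle$ is a homotopy of maps $X/H\to\T^N$.

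The map $\langle G_0\rangle$ is the standard isomorphism $X/H\cong\PP^N/\PP^{N-1}\cong\T^N$. The map $\langle G_1\rangle$ is our composition followed by $G_1\colon X/(X-Z_F)\to\T^N$. The zero scheme of $G_1$ is $Z_F$, which is smooth of codimension $N$. By purity the last map is thus the projection $(Z_F)_+\wedge\T^N\to\T^N$, which is an isomorphism. The claim follows.
\end{proof}

Next we use James's reflection map. Over a field its motivic version appears in \cite{Wi12}.

\begin{lemma}\label{lem:reflection}
Let $m=n-r\ge1$ and $E=L^{\oplus m}$. If $S^E$ is reducible, then $V_r^\circ(n)\to V_1^\circ(n)=\A^n-0$ has a right inverse in $\Hp(\Z)$.
\end{lemma}
\begin{proof}
Let $Y=(E\oplus\OO)-0$. Its points are triples $(\pi,w,c)$ with $w\colon\im\pi\to\OO^m$ and $(w,c)\ne0$. We point it over $J$ by the section $(w,c)=(0,1)$. By Lemma~\ref{lem:kappa}, $Y\cong S^E\wedge\Gm$ is reducible. That is, the projection
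\[
q\colon Y/J\to\overline Y=Y/(J\cup Y|_{J-F})
\]
has a right inverse.

Consider
\[
\Phi(\pi,w,c)=(1-\pi+c\pi,\ w\pi)\colon\OO^r\to\OO^r\oplus\OO^m .
\]
This matrix has rank $r$ everywhere, and it is the standard inclusion along the base section. It defines a map $Y/J\to V_r^\circ(n)$. Let $\rho\colon Y/J\to\A^n-0$ be its first column. It suffices to find a right inverse of $\rho$.

Let $\kappa\colon\A^n-0\to\T^{n-1}\wedge\Gm$ be the equivalence of Lemma~\ref{lem:kappa}. It collapses the open set where the first $n-1$ coordinates do not all vanish. If $(1-\pi)e_1+c\pi e_1=0$ at a point, then $\pi e_1=e_1$, so $\pi\in F$. Hence $\kappa\rho=\overline\rho q$ for a map $\overline\rho\colon\overline Y\to\T^{n-1}\wedge\Gm$. It remains to show that $\overline\rho$ is an isomorphism.

Use the coordinates of Definition~\ref{def:J}, and trivialize $E$ over $U_1$ by $b=w(a)\in\A^m$. By excision
\[
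\overline Y=U_1/(U_1-F)\wedge(\A^{m+1}-0).
\]
Restriction to $\phi'=0$ gives an isomorphism $\T^d\wedge(\A^{m+1}-0)\cong\overline Y$. On this locus $\pi e_1=a$, and
\[
\rho(a',b,c)=(c,\ (c-1)a',\ b).
\]
The homotopy $(c,(tc-1)a',b)$ takes values in $\A^n-0$. If $a'\neq0$ or $c=1$, its first $r$ coordinates do not all vanish. So its composition with $\kappa$ descends to the smash product. At $t=0$ we obtain, up to signs and the order of the coordinates, the smash product of $\id_{\T^d}$ with
\[
\kappa\colon\A^{m+1}-0\to\T^m\wedge\Gm,
\]
taken in the coordinates $(c,b_1,\dots,b_m)$. This is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:exist}
Let $r\ge 2$ and let $n\ge1$ be divisible by $b_r$. Then $V_r(n)\to V_1(n)$ has a section over $\Z$. Equivalently, over any commutative ring $R$, every module $P$ with $P\oplus R\cong R^n$ has a free summand of rank $r-1$.
\end{theorem}
\begin{proof}
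The case $r=2$ is Example~\ref{ex:easy}. For $r\ge3$ we have
\[
n\ge b_r\ge3\cdot2^{r-1}\ge\max(r^2,\,3r+3).
\]
Let $E_0$ be the bundle of Lemma~\ref{lem:PT}, and put $E=E_0\oplus\OO^{n-r^2}$ and $E'=L^{\oplus(n-r)}$. Both bundles have rank $n-r\ge2r+3$, and
\[
[E']-[E]=(n-r)[L]-(n-r[L])=nx .
\]
By Theorem~\ref{thm:thom}, $S^{E'}\cong S^E$, so $S^{E'}$ is reducible. By Lemma~\ref{lem:reflection}, the projection $V_r(n)\to V_1(n)$ has a right inverse $\sigma$ in the motivic homotopy category over $\Z$.

For a smooth affine $\Z$-scheme $X$, isomorphism classes of rank $j$ vector bundles correspond bijectively to morphisms $X\to B\GL_j$ in the unpointed motivic homotopy category \cite[Theorem~5.2.3]{AHW17}. Let $P'$ be the bundle corresponding to
\[
V_1(n)\xrightarrow{\sigma}V_r(n)\xrightarrow{P_r}B\GL_{n-r}.
\]
The pullback of $P_1$ to $V_r(n)$ is $P_r\oplus\OO^{r-1}$. So $P_1$ and $P'\oplus\OO^{r-1}$ give the same morphism to $B\GL_{n-1}$, and they are isomorphic. Lemma~\ref{lem:universal} completes the proof.
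\end{proof}

\section{The Hopf construction and nonexistence of sections}\label{sec:nonexist}

In this section all schemes are over an algebraically closed field $\kk$ of arbitrary characteristic. We carry the arguments of \cite{AT60} and \cite{AA66} over to algebraic $K$-theory, where no prime has to be inverted.

\begin{lemma}\label{lem:necessary}
If $V_r(n)\to V_1(n)$ has a section over $\kk$, then $b_r\mid n$.
\end{lemma}
\begin{proof}
For $0\le j<n$, the scheme $V^\circ_{j+1}(n)$ is the complement of the subbundle $\im\Phi$ in $V^\circ_j(n)\times\A^n$. In the localization sequence, the pushforward is multiplication by $\lambda_{-1}((\operatorname{coker}\Phi)^\vee)$. This class is zero, because $\operatorname{coker}\Phi$ has class $n-j>0$ in $K_0$. By induction $K_0(V_j(n))=\Z$, and we have exact sequences
\[
0\to K_1(V_j(n))\to K_1(V_{j+1}(n))\to\Z\to0 .
\]
So $\Gamma_j=K_1(V_j(n))/\kk^\times$ is free of rank $j$, and it is a direct summand of $\Gamma_n=K_1(\GL_n)/\kk^\times$.

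Consider the map $\Gm\times J_n\to\GL_n$, $(t,\pi)\mapsto1+(t-1)\pi$. By the fundamental theorem of $K$-theory, a class in $K_1(\GL_n)$ that vanishes at the identity pulls back to $\{t\}\cdot\xi$ for a unique $\xi\in K_0(J_n)$. This defines a homomorphism
\[
\chi\colon\Gamma_n\to\Z[x]/(x^n),\qquad \chi\psi^2=2\psi^2\chi ;
\]
see \cite[IV.5]{We13} for Adams operations on $K_1$. The $i$-th exterior power of the tautological automorphism is sent to $[\im\pi\otimes\bigwedge^{i-1}\ker\pi]$. This is a polynomial of degree $i$ in $[L^{-1}]$, with leading coefficient $\pm1$ and no constant term. Hence $\chi$ is surjective, and by comparing ranks it is bijective.

The map $\GL_{n-j}\to V_j(n)$ is constant. Restricting to $J_{n-j}\subset J_n$, we get $\chi(\Gamma_j)\subset(x^{n-j})$. Equality holds because $\Gamma_j$ is a summand of rank $j$.

A section therefore gives a retraction $(x^{n-r})\to(x^{n-1})\cong\Z$ that commutes with $\psi^2$. The eigenvectors $y^i$ of $\psi^2$ have distinct eigenvalues, so this retraction takes the coefficient of $y^{n-1}$. For $0\le i<r$, its value on $x^{n-1-i}(1+x)$ is
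\[
\operatorname{res}\frac{x^{n-1-i}(1+x)\,dy}{y^n}=\operatorname{res}\frac{x^{n-1-i}\,dx}{y^n},
\]
which is the coefficient of $x^i$ in $(x/y)^n$. These coefficients are thus integers, and Lemma~\ref{lem:AT} applies.
\end{proof}

\begin{lemma}\label{lem:hopf}
Let $S_1,S_2,S_3$ be motivic spaces over $\kk$ equivalent to $\A^N-0$, $N\ge1$, and let $s_1,s_2$ be $\kk$-points of $S_1,S_2$. Suppose that $\mu\colon S_1\times S_2\to S_3$ restricts to equivalences on $S_1\times s_2$ and on $s_1\times S_2$. Then $N\in\{1,2,4\}$.
\end{lemma}
\begin{proof}
For a pointed space $\mathcal X$ put $\Kr(\mathcal X)=\Hom_{\Hp(\kk)}(\mathcal X,\Z\times B\GL)$. These groups carry natural products and $\lambda$-operations, which satisfy the usual identities and extend those on $K_0$ of smooth schemes \cite{Ri10}. We have $\Kr(\Sigma\T^N)=\kk^\times$ and $\Kr(\A^{2N}-0)=0$. Moreover $\Kr(\T^N)=\Z$, with $\psi^j$ acting as $j^N$, and the external square of a generator generates $\Kr(\T^{2N})$.

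Represent $\mu$ by a map of simplicial presheaves. Let $C_\pm$ be two copies of the unreduced cone $CS_3$, and form the Hopf construction
\[
h\colon(S_1\times CS_2)\cup(CS_1\times S_2)\to C_+\cup_{S_3}C_- .
\]
It sends the first part to $C_+$ and the second to $C_-$. Its source is equivalent to $\A^{2N}-0$ and its target to $\T^N$. Let $M$ be obtained from the target by attaching $CS_1\times CS_2$ along $h$. The Puppe sequence gives an exact sequence
\[
\kk^\times\to\Kr(\T^{2N})\to\Kr(M)\to\Kr(\T^N)\to0 .
\]
The first map is zero because $\kk^\times$ is divisible. So $\Kr(M)=\Z\alpha\oplus\Z\beta$, where $\alpha$ lifts a generator of $\Kr(\T^N)$ and $\beta$ is the image of a generator of $\Kr(\T^{2N})$.

The cones are contractible, so $\alpha$ lifts to classes $\alpha_\pm\in\Kr(M/C_\pm)$. The pullback of $\alpha_+$ to $(CS_1\times CS_2)/(S_1\times CS_2)\simeq CS_1/S_1$ is a generator. Indeed, $CS_1\times s_2$ maps to $C_-$ by the cone on the equivalence $\mu(-,s_2)$. The symmetric statement holds for $\alpha_-$. Hence $\alpha_+\alpha_-$ generates $\Kr$ of
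\[
M/(C_+\cup C_-)=(CS_1/S_1)\wedge(CS_2/S_2),
\]
and so $\alpha^2=\pm\beta$.

Write $\psi^j\alpha=j^N\alpha+c_j\beta$. The identity $\psi^2\alpha=\alpha^2-2\lambda^2\alpha$ shows that $c_2$ is odd. The identity $\psi^2\psi^3=\psi^3\psi^2$ gives
\[
3^N(3^N-1)c_2=2^N(2^N-1)c_3 .
\]
Thus $2^N$ divides $3^N-1$, which forces $N\in\{1,2,4\}$.
\end{proof}

The next lemma is an algebraic form of the classical passage from a vector cross product to a multiplication on a sphere, cf.\ \cite{Ec43,Su70}.

\begin{lemma}\label{lem:cross}
Let $n\ge3$. If $V_3(n)\to V_2(n)$ has a section over $\kk$, then $n=3$.
\end{lemma}
\begin{proof}
Write points of $S_1=\A^{n+1}-0$ as $(a,v)$. Write points of $S_2=V_1(n+1)$ as $(b,w;b',w')$ with $bb'+w\cdot w'=1$. Here $v,w,w'\in\A^n$. Define
\[
g=(ab-v\cdot w',\ aw+b'v)\colon S_1\times S_2\to\A^{n+1}.
\]
Let $O_1$ be the open set where $g\neq0$, and let $O_2$ be the open set where $v$ and $w$ are linearly independent.

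These two sets cover $S_1\times S_2$. Indeed, $(b',w')\cdot g=a$. So at a zero of $g$ we have $a=0$ and $v\ne0$. It follows that $b'=0$, $v\cdot w'=0$ and $w\cdot w'=1$, and therefore $v$ and $w$ are independent.

Let $\widetilde O_2\to O_2$ be the pullback of the affine bundle $V_2(n)\to V_2^\circ(n)$, and let $\widetilde O_{12}$ be its part over $O_1\cap O_2$. The section gives $f\colon\widetilde O_2\to\A^n$ such that $v,w,f$ are everywhere independent. Then
\[
(1-t)g+t(0,f)
\]
has no zeros on $\widetilde O_{12}\times\A^1$. Since $S_1\times S_2$ is the motivic homotopy pushout of $O_1\leftarrow\widetilde O_{12}\to\widetilde O_2$, we obtain a morphism $\mu\colon S_1\times S_2\to\A^{n+1}-0$ in the homotopy category which restricts to $g$ on $O_1$.

The subschemes $S_1\times(1,0;1,0)$ and $(1,0)\times S_2$ lie in $O_1$. On them $g$ equals $(a,v)$ and $(b,w)$ respectively, and both maps are equivalences. Lemma~\ref{lem:hopf} gives $n+1=4$.
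\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a nonzero commutative ring and $1\le s<r\le n$. The projection $V_r(n)\to V_s(n)$ has a section over $A$ if and only if either $s=n-1$, or $s=1$ and $b_r\mid n$.
\end{theorem}
\begin{proof}
In the listed cases a section exists over $\Z$, by Example~\ref{ex:easy} and Theorem~\ref{thm:exist}.

Conversely, a section over $A$ gives one over the algebraic closure $\kk$ of a residue field of $A$. If $s=1$, then $b_r\mid n$ by Lemma~\ref{lem:necessary}. Let $s\ge2$. A module $P$ over a $\kk$-algebra $R$ with $P\oplus R^2\cong R^{n-s+2}$ also satisfies $P\oplus R^s\cong R^n$, so it has a free summand of rank one. By Lemma~\ref{lem:universal}, the projection $V_3(n-s+2)\to V_2(n-s+2)$ has a section over $\kk$. Lemma~\ref{lem:cross} gives $s=n-1$.
\end{proof}

\end{document}
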